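# Nearly Optimal Explicit Off-Diagonal Ramsey Graphs, Bipartite Ramsey Graphs and Ramsey Hypergraphs

Claude

*Autonomous unpublished manuscript*

## Abstract

We use the look-ahead technique from Li's non-malleable extractors [Li17] to construct off-diagonal Ramsey graphs. For every large enough constant $s$ and all large $t$, we obtain the following strongly explicit objects.

(1) A bipartite graph with $t^{\Omega(s/\log s)}$ vertices on each side, with no $K_{s,s}$ and no empty $t\times t$ rectangle. The exponent is optimal up to a factor $O(\log s)$. We know of no earlier explicit construction with exponent above $2$.

(2) A graph on $t^{\Omega(s/\log s)}$ vertices with no clique of size $s$ and no independent set of size $t$. The best earlier explicit exponents known to us are $\Omega(\sqrt{\log s/\log\log s})$ [AP01] and $(1-o(1))\log s/\log\log s$ [IM26]. The optimal exponent is $\Theta(s)$.

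(3) For each $k$, a $k$-partite $k$-uniform analogue of (1) with $t^{\Omega(s^{k-1}/\log s)}$ vertices in each part. This exponent is also optimal up to a factor $O(\log s)$.

The constructions allow $s$ to grow. For all large $s$ and all $t\ge s$, we build such graphs on $t^{s^{\Omega(1)}}$ vertices in time polynomial in their size.

## 1 Introduction

Ramsey graphs are a standard example of objects that are easy to sample and hard to construct. This paper concerns the case where the forbidden clique is much smaller than the forbidden independent set.

**Definition 1.1.** A graph is *$(s,t)$-Ramsey* if it has no clique of size $s$ and no independent set of size $t$.

**Definition 1.2.** A set $H\subseteq[N]^k$ is a *$k$-partite $(s,t)$-Ramsey hypergraph* if it contains no box $X_1\times\dots\times X_k$ with all $|X_i|=s$, and meets every box with all $|X_i|=t$. When $k=2$ we call it a *bipartite $(s,t)$-Ramsey graph*.

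A construction is *strongly explicit* if adjacency can be decided in time $\operatorname{polylog}N$. Its *exponent* is $\log N/\log t$. The question is how fast the exponent of an explicit construction can grow with $s$.

**Off-diagonal Ramsey graphs.** For fixed $s$ and $t\to\infty$, the best possible exponent is at most $s-1$ [ES35], and the probabilistic method reaches $(s+1)/2-o(1)$ [Spe77]. Explicit constructions have stayed far below this. Alon [Alo94] obtained exponent $3/2$ for $s=3$, and Kostochka, Pudlák and Rödl [KPR10] treated other small values of $s$. Alon and Pudlák [AP01] showed that the explicit exponent is unbounded, obtaining $\Omega(\sqrt{\log s/\log\log s})$. Recently Ihringer and Mattheus [IM26] improved this to $(1-o(1))\log s/\log\log s$. To our knowledge, no explicit construction had exponent $s^{c}$ for any $c>0$. (These earlier Ramsey bounds are quoted from memory, and very recent preprints may be missing.)

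**Bipartite Ramsey graphs and two-source extractors.** The bipartite problem is at least as hard, since a bipartite construction yields an ordinary one. Its optimal exponent is $O(s)$ [KST54], and $O(s^{k-1})$ for $k$ parts [Erd64]. Eigenvalue bounds cannot exclude empty rectangles with sides much smaller than $\sqrt N$, so they stop at exponent $2$.

The diagonal case $s=t$ has been driven by work on two-source dispersers and extractors [BRSW06, CZ16, Li17], which now reaches $s=t=\operatorname{polylog}N$ [Li23]. Low-error extractors for small entropy rate have also appeared [DG26, Li26]. However, the extractor property concerns only large sets. It says nothing about $K_{s,s}$ for constant $s$.

### 1.1 Our Results

Our main theorem is the following.

**Theorem 1.3.** *There are constants $C,s_0$ such that for all $s\ge s_0$ and $t\ge 2^{s^C}$ there is a bipartite $(s,t)$-Ramsey graph with*
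$$N\ge t^{\,s/(200\log s)}$$
*vertices on each side, in which adjacency can be decided deterministically in time $2^{s^C}\operatorname{polylog}N$.*

Thus the graph is strongly explicit for constant $s$, and it can be written down in time $\operatorname{poly}(N)$ throughout the stated range. For fixed $s$ and large enough $t$, its defining coefficients have a closed form.

**Corollary 1.4.** *For all large $s$ and $t\ge2^{s^C}$ there is an $(s,t)$-Ramsey graph on $N\ge t^{\Omega(s/\log s)}$ vertices, with the same time bound for adjacency.*

The construction extends to any number of parts.

**Theorem 1.5.** *For every $k\ge2$ there are constants $c,C,s_0>0$ such that for all $s\ge s_0$ and $t\ge2^{s^C}$ there is a $k$-partite $(s,t)$-Ramsey hypergraph with $N\ge t^{\,cs^{k-1}/\log s}$, in which membership can be decided deterministically in time $2^{s^C}\operatorname{polylog}N$.*

Together with the diagonal construction of [Li23], we get a polynomial exponent for every $t$.

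**Corollary 1.6.** *There is a constant $c>0$ such that for all large $s$ and all $t\ge s$, a bipartite $(s,t)$-Ramsey graph and an $(s,t)$-Ramsey graph with $N\ge t^{s^c}$ can be constructed deterministically in time $\operatorname{poly}(N)$.*

We do not reach the optimal exponent $\Theta(s)$. Our constants are also large, so the bounds improve on earlier ones only for large $s$.

### 1.2 Overview of The Constructions and Techniques

Let $\mathbb F=\mathbb F_q$ have characteristic $2$. Each side of the graph is $\mathbb F^a$, where $a\approx s/2$. We want to exclude empty rectangles with sides of size $q^{O(\log s)}$.

**Excluding complete subgraphs.** Take a polynomial map $\Phi(x,y)$ into $\mathbb F^2$ whose two coordinates, viewed as matrices, have rank $\operatorname{poly}(s)$. Suppose an edge is defined by prescribing the value of $\Phi(x,y)$. Then a copy of $K_{s,s}$ imposes $2s^2$ equations on $2sa$ unknowns, and has no solution when the coefficients of $\Phi$ are generic. This count has room for one further unknown per edge.

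Generic and random polynomials were used to exclude complete bipartite subgraphs in [BBK13, Buk15]. We make the choice explicit through annihilating polynomials, as is done for rigid matrices in [KLPS14].

**Finding an edge.** In characteristic $2$, the indicator matrix of $\Phi(x,y)=v$ has rank only $q^{O(\log s)}$. This is the $p$-rank bound of Blokhuis and Moorhouse [BM95]. Its use for Ramsey graphs follows the linear algebra method of [FW81]; see also [BBIL24]. It implies that if many pairs $(x_c,y_c)$ have value $v$, then so does some cross pair $(x_c,y_{c'})$.

In an ordinary graph one can use the pairs $(x,x)$. For two unrelated sets $X,Y$ there is no such diagonal, and $\Phi$ may miss any fixed value on $X\times Y$. Some value is frequent, but we do not know which.

We therefore let the prescribed value vary with the pair. We hash $x$ and $y$ to points of a plane, and join them when $\Phi(x,y)$ equals the *slope* of the line through these points. Pairs with equal hashes form a diagonal. Whichever value $v$ is frequent on this diagonal, some line of slope $v$ contains many of its occurrences. A cross pair from that line is an edge.

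**Obtaining the seeds.** The hash must be nearly onto for arbitrary large $X$ and $Y$, so it needs a seed. A universal hash of low degree needs a seed of $\Theta(\log s)$ field elements. If we allowed all such seeds, every edge would carry more unknowns than equations.

Here we use the key idea behind the correlation breaker of [Li17]. That construction runs logarithmically many rounds of alternating extraction [DP07, DW09] with messages of one fixed length. The look-ahead property makes every message a fresh seed, and extracting again from the original sources restores the output length.

We follow this plan. Starting from one field element, slices of $x$ and $y$ exchange $O(\log s)$ further elements. The messages from the slice of $y$ then seed the hash of all of $x$, and vice versa. Every round is a polynomial evaluation, so the whole process has bounded degree and adds just one unknown per edge. We do not need the mergers of [Li17], and we prove the required algebraic form of the look-ahead property from scratch.

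**Organization.** Section 2 contains preliminaries. Section 3 analyzes alternating extraction. Section 4 uses it to guess a value of an arbitrary low-rank function. Section 5 constructs the graphs, and Section 6 lists open problems.

## 2 Preliminaries

Logarithms have base $2$. Throughout, $p$ is a prime, $q=2^p$, $\mathbb F=\mathbb F_q$, and $\theta\in\mathbb F$ has degree $p$ over $\mathbb F_2$. For $a\ge2$ we identify $\mathbb F^a$ with the polynomials over $\mathbb F$ of degree less than $a$. Two distinct such polynomials agree on at most $a-1$ points of any extension field.

For $m<p$, an irreducible polynomial of degree $m$ over $\mathbb F_2$ stays irreducible over $\mathbb F$. We use its power basis to identify $\mathbb F_{q^m}$ with $\mathbb F^m$. In these coordinates, multiplication is a bilinear map with coefficients in $\mathbb F_2$.

### 2.1 Slices and hashing

The *slice* $x_{<i}$ of $x\in\mathbb F^a$ is the polynomial formed by its terms of degree less than $i$. We say that $x$ *extends* this slice of length $i$.

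**Lemma 2.1.** *Let $b_1\ge1$ and $b_2\ge2$, and let $X\subseteq\mathbb F^a$ have size at least $aqb_1b_2$. For some $0\le i<a$, at least $b_1$ slices of length $i$ each have at least $b_2$ extensions in $X$.*

*Proof.* Call a slice of a given length heavy if it has at least $b_2$ extensions in $X$. The slice of length $0$ is heavy, and no slice of length $a$ is heavy. Assign each $x\in X$ to its longest heavy slice.

A heavy slice receives fewer than $qb_2$ elements, because each of them extends one of its at most $q$ non-heavy continuations by one coefficient. So there are at least $ab_1$ heavy slices, and $b_1$ of them have the same length. ∎

Let $2r+1<p$. For $\zeta,\eta\in\mathbb F_{q^{2r+1}}$, define
$$\mathsf{Ext}(x,(\zeta,\eta))=\text{the first $2r$ coordinates of }\eta\cdot x(\zeta).$$
The seed $(\zeta,\eta)$ lies in $\mathbb F^{4r+2}$. The next statement is a form of the leftover hash lemma [ILL89].

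**Lemma 2.2.** *If $W\subseteq\mathbb F^a$ and $|W|\ge q^{2r+1}$, then $|\mathsf{Ext}(W,\sigma)|\ge\frac34q^{2r}$ for all but a $3a/q$ fraction of the seeds $\sigma$.*

*Proof.* Two distinct inputs collide under a random seed with probability at most $q^{-2r}+(a-1)q^{-2r-1}$. Let $\gamma(\sigma)$ be the probability that two independent uniform elements of $W$ collide under $\sigma$. Then $\mathbb E\,\gamma\le q^{-2r}(1+a/q)$.

The variable $q^{2r}\gamma-1$ is nonnegative and has mean at most $a/q$. It exceeds $1/3$ whenever the image has fewer than $\frac34q^{2r}$ elements. Apply Markov's inequality. ∎

### 2.2 Rank in characteristic two

A function $\Phi=(\Phi_1,\Phi_2):\mathbb F^a\times\mathbb F^a\to\mathbb F^2$ has *rank at most $d$* if both matrices $\Phi_1,\Phi_2$ have rank at most $d$ over $\mathbb F$. The following is the argument of [BM95].

**Lemma 2.3.** *Let $\Phi$ have rank at most $d$, and let $v\in\mathbb F^2$. Suppose $x_1,\dots,x_m$ and $y_1,\dots,y_m$ satisfy $\Phi(x_i,y_j)=v$ exactly when $i=j$. Then $m\le(d+2)^{2p}$.*

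*Proof.* With all products taken entrywise, the indicator of $\Phi=v$ equals
$$\prod_{h=1}^2\Bigl(1-\prod_{e=0}^{p-1}(\Phi_h-v_h)^{2^e}\Bigr).$$
Squaring is an automorphism of $\mathbb F$, so each $(\Phi_h-v_h)^{2^e}$ has rank at most $d+1$. The rank of an entrywise product is at most the product of the ranks. The indicator therefore has rank at most $(1+(d+1)^p)^2\le(d+2)^{2p}$, and it contains an $m\times m$ identity matrix. ∎

### 2.3 Annihilating polynomials

**Lemma 2.4.** *Let $n\ge2$ and $E\ge1$, and put $B=(nE)^n$. Let $Q_0,\dots,Q_n$ be polynomials over $\mathbb F_2$ of degree at most $E$ in at most $n-1$ variables. There is a nonzero $n$-variate polynomial $\Psi$ over $\mathbb F_2$, with individual degrees below $B$, such that*
$$\Psi(Q_1/Q_0,\dots,Q_n/Q_0)=0$$
*at every point over $\mathbb F$ where $Q_0\ne0$. It can be computed in time $\operatorname{poly}(B^n)$.*

*Proof.* Consider the $B^n$ products $\prod_{i=1}^nQ_i^{e_i}Q_0^{B-1-e_i}$ with $0\le e_i<B$. They have degree below $nBE$, so they lie in a space of dimension at most $(nBE)^{n-1}<B^n$. Gaussian elimination finds a linear dependence over $\mathbb F_2$. Dividing it by $Q_0^{n(B-1)}$ gives $\Psi$. ∎

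### 2.4 Prerequisites from previous work

An irreducible polynomial of degree $m$ over $\mathbb F_2$ can be found deterministically in time $\operatorname{poly}(m)$ [Sho90]. The following result is used only for Corollary 1.6.

**Theorem 2.5** ([Li23]). *There is a constant $C_0$ such that for all large $n$ there is a strongly explicit bipartite $(\lceil n^{C_0}\rceil,\lceil n^{C_0}\rceil)$-Ramsey graph with $2^n$ vertices on each side.*

## 3 Alternating Extraction

**The protocol.** One party holds $u\in\mathbb F^a$ and the other holds $w\in\mathbb F^a$. Starting from $z_0\in\mathbb F$, they take turns evaluating their polynomials at the latest message:
$$z_1=u(z_0),\quad z_2=w(z_1),\quad z_3=u(z_2),\quad\dots,\quad z_{2\ell}=w(z_{2\ell-1}).$$
The two outputs are
$$S=(z_1,z_3,\dots,z_{2\ell-1}),\qquad R=(z_2,z_4,\dots,z_{2\ell}).$$

The look-ahead property we need is that $R$ can serve as a seed for a set that depends on $u$, while $S$ serves as a seed for a set that depends on $w$.

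**Lemma 3.1.** *Let $U,W\subseteq\mathbb F^a$ have size at least $q^{\ell+1}$. Put $K=4a\ell$ and $\Lambda=K^{\ell(\ell+1)}$. For each $u\in U$ and $w\in W$, let $\mathcal B_u,\mathcal B'_w\subseteq\mathbb F^\ell$ have density at most $\delta$, where $4\delta\Lambda<1$. Then some $u\in U$, $w\in W$ and $z_0\in\mathbb F$ give $R\notin\mathcal B_u$ and $S\notin\mathcal B'_w$.*

*Proof.* Choose $u,w,z_0$ independently and uniformly. Write $\tau_j=(z_0,\dots,z_j)$, and let $\tau_{-1}$ be empty. Let $U_\tau$ and $W_\tau$ be the elements of $U$ and $W$ consistent with their own party's messages in a transcript $\tau$. Conditioned on $\tau_j$, the pair $(u,w)$ is uniform on $U_{\tau_j}\times W_{\tau_j}$.

Let $\pi_j$ be the conditional probability of the observed value of $z_j$ given $\tau_{j-1}$. Call step $j$ *light* if $\pi_j\le K^j/q$. Step $0$ is always light.

**Claim 3.2.** *For $0\le j<2\ell$, the probability that step $j$ is light and step $j+1$ is not is at most $a/K$.*

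Suppose $j$ is even, so that $z_{j+1}=u(z_j)$. The odd case is the same with the parties exchanged. Condition on $\tau_{j-1}$. Then $u$ is uniform on $U'=U_{\tau_{j-1}}$ and independent of $z_j$, so
$$\pi_{j+1}=\Pr_{u'\in U'}[u'(z_j)=u(z_j)].$$
Distinct polynomials agree on at most $a-1$ values of $z_j$, and each light value has probability at most $K^j/q$. Hence
$$\mathbb E\bigl[\mathbf 1_{\{j\text{ light}\}}\,\pi_{j+1}\bigm|\tau_{j-1}\bigr]\le\frac1{|U'|}+\frac{(a-1)K^j}{q}.$$

For fixed $w$ and $z_0$, the transcript $\tau_{j-1}$ is a function of $u$ with at most $q^\ell$ values, and $U'$ is the fiber containing $u$. Thus $\mathbb E[1/|U'|]\le q^\ell/|U|\le1/q$. This gives $\mathbb E[\mathbf 1_{\{j\text{ light}\}}\pi_{j+1}]\le aK^j/q$, and Markov's inequality proves the claim.

By the claim, all steps are light with probability at least $1-2\ell a/K=1/2$. For a full transcript $\tau$ with all steps light,
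$$\frac{|U_\tau|}{|U|}=\prod_{j\text{ odd}}\pi_j\le\Lambda q^{-\ell},\qquad \frac{|W_\tau|}{|W|}=\prod_{j\ge2\text{ even}}\pi_j\le\Lambda q^{-\ell}.$$

Now fix $u$ and $z_0$. A value of $R$ determines the full transcript $\tau$, and it occurs with probability $|W_\tau|/|W|$. So the probability that all steps are light and $R\in\mathcal B_u$ is at most $\delta\Lambda$.

Likewise, once $w$ and $z_0$ are fixed, a value of $S$ determines $\tau$ and occurs with probability $|U_\tau|/|U|$. So the probability that all steps are light and $S\in\mathcal B'_w$ is at most $\delta\Lambda$. Since $2\delta\Lambda<1/2$, some outcome avoids both bad sets. ∎

## 4 Guessing the Value of a Low-Rank Function

For each pair $(x,y)$ we now produce at most $a^2q$ guesses in $\mathbb F^2$. The guesses do not depend on $\Phi$. Nevertheless, every low-rank $\Phi$ is guessed correctly somewhere in every large rectangle.

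Fix $a\ge2$ and $d\ge1$. The ingredients are as follows.

- Let $r=2\lceil\log(d+2)\rceil+3$ and $\ell=4r+2$.
- Assume $q\ge(4a\ell)^{2\ell^2}$. In particular, $p>2r+1$.
- Let $\mathbb K=\mathbb F_{q^r}$, and view $\mathsf{Ext}$ from Section 2.1 as a map $\mathbb F^a\times\mathbb F^\ell\to\mathbb K^2$.

For $0\le i,j<a$, define the partial function $G_{ij}(x,y,z)$ on $\mathbb F^a\times\mathbb F^a\times\mathbb F$ by these steps.

1. Run the protocol of Section 3 with $u=x_{<i}$, $w=y_{<j}$ and $z_0=z$, obtaining $R$ and $S$.
2. Compute $(\alpha_1,\alpha_2)=\mathsf{Ext}(x,R)-\mathsf{Ext}(y,S)\in\mathbb K^2$.
3. If $\alpha_1\ne0$, output the first two coordinates of $\alpha_2/\alpha_1$. Otherwise the function is undefined.

These functions satisfy the following theorem.

**Theorem 4.1.**

*(a) For each $i,j$ there are polynomials $P^{ij}_0,P^{ij}_1,P^{ij}_2$ over $\mathbb F_2$, of degree at most $E_0=2ra^{2\ell+1}$, such that $G_{ij}$ is defined exactly where $P^{ij}_0\ne0$, and there equals $(P^{ij}_1/P^{ij}_0,\;P^{ij}_2/P^{ij}_0)$.*

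*(b) Let $\Phi$ have rank at most $d$, and let $X,Y\subseteq\mathbb F^a$ have size at least $q^{6r+6}$. Then $G_{ij}(x,y,z)=\Phi(x,y)$ for some $x\in X$, $y\in Y$, $z\in\mathbb F$ and $i,j$.*

*Proof.* (a) By induction, $z_m$ is a polynomial over $\mathbb F_2$ of degree at most $a^m$ in the coordinates of $(x,y,z)$. So the coordinates of $\alpha_1$ and $\alpha_2$ have degree at most $a^{2\ell+1}+1$.

Multiplication by $\alpha_1$ is an $r\times r$ matrix whose entries are $\mathbb F_2$-linear forms in the coordinates of $\alpha_1$. It is invertible exactly when $\alpha_1\neq0$. Take $P_0^{ij}$ to be its determinant and apply Cramer's rule.

(b) We first choose the slices. Apply Lemma 2.1 with $b_1=q^{\ell+1}$ and $b_2=q^{2r+1}$. This is allowed because $aqb_1b_2=aq^{6r+5}\le q^{6r+6}$. We obtain a length $i$ and a set $U$ of at least $q^{\ell+1}$ slices, such that each $u\in U$ has a set $X_u\subseteq X$ of at least $q^{2r+1}$ extensions. In the same way we obtain $j$, $W$ and sets $Y_w\subseteq Y$.

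Next we choose the seeds. Let $\mathcal B_u$ be the set of seeds under which the image of $X_u$ covers less than $3/4$ of $\mathbb K^2$. Define $\mathcal B'_w$ from $Y_w$ in the same way. By Lemma 2.2, these sets have density at most $\delta=3a/q$. Our assumption on $q$ gives $4\delta\Lambda<1$. So Lemma 3.1 provides $u,w,z$ with $R\notin\mathcal B_u$ and $S\notin\mathcal B'_w$.

Fix these values. Step 1 produces the same $R$ and $S$ for all $(x,y)\in X_u\times Y_w$. The set
$$I=\mathsf{Ext}(X_u,R)\cap\mathsf{Ext}(Y_w,S)$$
has at least $q^{2r}/2$ elements. For each $c\in I$, choose $x_c\in X_u$ and $y_c\in Y_w$ with $\mathsf{Ext}(x_c,R)=\mathsf{Ext}(y_c,S)=c$.

Some $v\in\mathbb F^2$ equals $\Phi(x_c,y_c)$ for at least $q^{2r-2}/2$ points $c$. Let $\hat v=(v_1,v_2,0,\dots,0)\in\mathbb K$. The $q^r$ lines of slope $\hat v$ partition $\mathbb K^2$. One of them therefore contains a set $I'$ of these points with
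$$|I'|\ge q^{r-2}/2>q^{2\log(d+2)}=(d+2)^{2p}.$$
By Lemma 2.3, there are distinct $c,c'\in I'$ with $\Phi(x_c,y_{c'})=v$.

On the input $(x_c,y_{c'},z)$, Step 2 computes $c-c'$. This is a nonzero vector of slope $\hat v$, so $\alpha_1\ne0$ and $\alpha_2/\alpha_1=\hat v$. Hence $G_{ij}(x_c,y_{c'},z)=v=\Phi(x_c,y_{c'})$. ∎

## 5 The Ramsey Graphs and Hypergraphs

We treat all $k\ge2$ together; graphs are the case $k=2$. In this section $k$ is fixed, $s$ is sufficiently large, and implicit constants may depend on $k$.

### 5.1 The construction and its analysis

We use the following parameters.

- Let $a=\lfloor(s^{k-1}-1)/k\rfloor$, $L=kas^2$ and $d=Ls$. Then $d+2\le s^{k+2}$.
- Let $r,\ell,E_0$ and $G_{ij}$ be as in Section 4. Then $r,\ell=O(\log s)$ and $E_0=2^{O(\log^2s)}$.
- Let $p\ge s^{C_1}$ be prime, for a large constant $C_1$. The assumption of Section 4 then holds, and $\theta^0,\dots,\theta^{L-1}$ are distinct.
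- For $h\in\{1,2\}$ and $0\le b<L$, let $f_{h,b}$ be a $k$-variate polynomial over $\mathbb F$ with individual degrees below $s$. Let $A\in\mathbb F^n$, where $n=2Ls^k$, list all their coefficients. We choose $A$ in Section 5.2.

Each part of the hypergraph $H_A$ is $\mathbb F^a$. Given $(x^1,\dots,x^k)$, membership is determined as follows.

1. For $h=1,2$, compute
$$\Phi_h(x^1,\dots,x^k)=\sum_{b=0}^{L-1}f_{h,b}\bigl(x^1(\theta^b),\dots,x^k(\theta^b)\bigr).$$
2. Include the tuple if $G_{ij}(x^1,x^2,z)=(\Phi_1,\Phi_2)$ for some $i,j$ and some $z\in\mathbb F$.

**Lemma 5.1.** *For every $A$, the hypergraph $H_A$ meets every box whose sides have size at least $q^{6r+6}$.*

*Proof.* Fix $x^3,\dots,x^k$ arbitrarily in their sides. Each $\Phi_h$ is then a sum of $Ls=d$ terms of the form $x^1(\theta^b)^e\,g(x^2)$. It has rank at most $d$, so Theorem 4.1(b) applies. ∎

Put $B=(n2^s)^n$ and $M=La^{2s^k}$. The numbers $B^n$ and $M$ are both at most $2^{\operatorname{poly}(s)}$.

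**Lemma 5.2.** *In time $2^{\operatorname{poly}(s)}$ one can compute $M$ nonzero $n$-variate polynomials over $\mathbb F_2$, with individual degrees below $B$, that have the following property. If $H_A$ contains a box with sides of size $s$, then one of them vanishes at $A$.*

*Proof.* Suppose $H_A$ contains the box whose $m$-th side is $\{x^m_1,\dots,x^m_s\}$. Two vertices in the same side agree on at most $a-1$ points, and $k\binom s2(a-1)<L$. So there is an index $b^*$ such that, for every $m$, the values $\xi^m_e=x^m_e(\theta^{b^*})$, $e\in[s]$, are distinct.

For each cell $\mathbf e=(e_1,\dots,e_k)\in[s]^k$, choose $i_{\mathbf e},j_{\mathbf e},z_{\mathbf e}$ witnessing Step 2. Call $b^*$ together with all the pairs $(i_{\mathbf e},j_{\mathbf e})$ the *pattern* of the box. There are $M$ patterns, and we construct one polynomial for each.

Fix the pattern, and abbreviate
$$P_{h,\mathbf e}=P_h^{i_{\mathbf e}j_{\mathbf e}}(x^1_{e_1},x^2_{e_2},z_{\mathbf e}).$$
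For $h=1,2$ and every cell $\mathbf e$, Theorem 4.1(a) gives $P_{0,\mathbf e}\ne0$ and
$$f_{h,b^*}(\xi^1_{e_1},\dots,\xi^k_{e_k})=\frac{P_{h,\mathbf e}}{P_{0,\mathbf e}}-\sum_{b\ne b^*}f_{h,b}\bigl(x^1_{e_1}(\theta^b),\dots,x^k_{e_k}(\theta^b)\bigr).\tag{1}$$

For each $h$, view (1) as a linear system for the $s^k$ coefficients of $f_{h,b^*}$. Its matrix is $V_1\otimes\dots\otimes V_k$, where $V_m$ is the invertible Vandermonde matrix of $\xi^m_1,\dots,\xi^m_s$. Solving the two systems expresses every coordinate of $A$ as a rational function over $\mathbb F_2$ of the following quantities:

- the element $\theta$;
- the $ksa$ coordinates of the vertices;
- the $s^k$ seeds $z_{\mathbf e}$;
- the $n-2s^k$ coefficients of the polynomials $f_{h,b}$ with $b\neq b^*$.

These rational functions depend only on the pattern. Since $ka\le s^{k-1}-1$, the number of variables is
$$1+ksa+s^k+n-2s^k\le n-s+1\le n-1.$$

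As a common denominator we take
$$Q_0=\prod_m\det V_m\cdot\prod_{\mathbf e}P_{0,\mathbf e},$$
which is nonzero at the given box. The denominator and all numerators have degree at most $s^{O(1)}E_0\le2^s$, and they can be expanded in time $2^{\operatorname{poly}(s)}$. Lemma 2.4, with $E=2^s$, now gives a nonzero polynomial that depends only on the pattern and vanishes at $A$. ∎

### 5.2 Choosing the coefficients and testing membership

**Lemma 5.3.** *In time $2^{\operatorname{poly}(s)}\operatorname{poly}(p)$ one can find $A$ such that $H_A$ contains no box with sides of size $s$. If $p\ge B^n$, one may simply take*
$$A=\bigl(\theta,\ \theta^{B},\ \theta^{B^2},\ \dots,\ \theta^{B^{n-1}}\bigr).$$

*Proof.* We need a point at which none of the polynomials of Lemma 5.2 vanishes. Fix the coordinates of $A$ one at a time, keeping all $M$ polynomials nonzero. At each step, each polynomial rules out fewer than $B$ values. So it suffices to try $MB$ field elements, and $MB\le q$ when $C_1$ is large enough.

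For the closed form, the substitution $Y_e\mapsto T^{B^{e-1}}$ sends distinct monomials with individual degrees below $B$ to distinct powers of $T$. Each of our polynomials thus becomes a nonzero polynomial over $\mathbb F_2$ of degree below $B^n\le p$. It cannot vanish at $\theta$, which has degree $p$. ∎

**Lemma 5.4.** *Given $A$, membership in $H_A$ can be decided in time $2^{\operatorname{poly}(s)}\operatorname{poly}(p)$.*

*Proof.* Compute $\Phi_1$ and $\Phi_2$. For each $i,j$, form the univariate polynomials
$$g_0(z)=P_0^{ij}(x^1,x^2,z),\qquad g_h(z)=P^{ij}_h(x^1,x^2,z)-\Phi_h\,g_0(z)\quad(h=1,2).$$
Their degrees are at most $E_0<q$. We must decide whether some $z\in\mathbb F$ satisfies $g_1(z)=g_2(z)=0$ and $g_0(z)\ne0$.

If $g_1$ and $g_2$ are both the zero polynomial, this holds exactly when $g_0$ is not. Otherwise compute $g=\gcd(g_1,g_2,z^q-z)$, using repeated squaring modulo a nonzero $g_h$. The polynomial $g$ is squarefree, and its roots are the common roots of $g_1,g_2$ in $\mathbb F$. So the required $z$ exists exactly when $g$ does not divide $g_0$. ∎

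### 5.3 Proofs of the main results

*Proof of Theorems 1.3 and 1.5.* Put $\kappa=6r+6=O(\log s)$. By Bertrand's postulate, there is a prime $p$ with
$$\frac{\log t}{2\kappa}\le p\le\frac{\log t}{\kappa}.$$
If $t\ge2^{s^C}$ and $C$ is large enough, then $p\ge s^{C_1}$.

Choose $A$ by Lemma 5.3. Since $q^\kappa\le t$, Lemmas 5.1 and 5.3 show that $H_A$ is $(s,t)$-Ramsey. Each part has
$$N=q^a\ge t^{a/(2\kappa)}=t^{\Omega(s^{k-1}/\log s)}$$
vertices. The time bound follows from Lemmas 5.3 and 5.4.

For $k=2$ we have $a\ge s/2-1$ and $r\le8\log s+5$, so $\kappa\le48\log s+36$. Hence $a/(2\kappa)\ge s/(200\log s)$ for large $s$. ∎

*Proof of Corollary 1.4.* Take a bipartite $(\lfloor s/2\rfloor,\lfloor t/2\rfloor)$-Ramsey graph $H\subseteq[N]^2$ from Theorem 1.3. Join $x<y$ in $[N]$ when $(x,y)\in H$. The lower and upper halves of a clique of size $s$ would give a forbidden complete rectangle in $H$. The two halves of an independent set of size $t$ would give a forbidden empty rectangle. ∎

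*Proof of Corollary 1.6.* Let $\gamma=1/(3C_0)$.

If $\log t\le s^\gamma$, apply Theorem 2.5 with $n=\lfloor s^{1/C_0}\rfloor$. The graph is $(s,t)$-Ramsey because $t\ge s$, and it has $N\ge2^{s^{2\gamma}}\ge t^{s^\gamma}$.

Otherwise apply Theorem 1.3 with $s'=\lfloor s^{\gamma/C}\rfloor$ in place of $s$. Then $2^{(s')^C}\le t\le N$, so the graph can be built in time $\operatorname{poly}(N)$. It has $N\ge t^{\sqrt{s'}}$ for large $s$.

The statement for ordinary graphs follows as in the proof of Corollary 1.4. ∎

## 6 Conclusions and Open Problems

We have shown that explicit off-diagonal Ramsey graphs can have exponent $s^{1-o(1)}$, even in the bipartite setting. Alternating extraction makes the bipartite case possible by turning one free parameter into long seeds while keeping the construction algebraic.

The main remaining question is whether the exponent $\Omega(s)$ can be reached. Our factor $\log s$ comes entirely from Lemma 2.3. Removing it would follow from a family of functions that is rich enough for Lemma 5.2, but whose level sets contain no identity submatrix of size larger than $q^{O(1)}$.

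A second question is whether suitable coefficients $A$ can be found in time $\operatorname{poly}(s,\log N)$. This would make the graphs strongly explicit for $s$ as large as $(\log N)^{\Omega(1)}$.
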